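# Synchronization and convergence to equilibrium for exclusion processes on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the exclusion process on $\mathbb Z^d$ with a translation-invariant jump kernel whose support generates $\mathbb Z^d$. We prove that, started from any shift-ergodic law, it converges to the Bernoulli measure of the same density. No assumption is made on the dimension, symmetry, drift or moments of the kernel. The convergence holds in Ornstein's $\bar d$-distance, and two ergodic configurations of equal density synchronize when driven by the same clocks. For non-symmetric kernels, convergence was previously known in dimension one with nonzero drift.

## 1. Introduction

Let $X=\{0,1\}^{\mathbb Z^d}$, $d\ge1$, and let $p$ be a probability on $\mathbb Z^d$ with $p(0)=0$. Our only assumption is

$$\text{the support of }p\text{ generates }\mathbb Z^d\text{ as a group.}\tag{A}$$

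The exclusion process has semigroup $P_t$ and generator

$$Lf(\eta)=\sum_{x,z}p(z)\,\eta(x)(1-\eta(x+z))\,\nabla_{x,x+z}f(\eta),\qquad \nabla_{x,y}f(\eta)=f(\eta^{x,y})-f(\eta),$$

where $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged. Each ordered pair $(x,y)$ carries an independent Poisson clock of rate $p(y-x)$. When it rings, a particle at $x$ moves to $y$ if $y$ is empty. This defines a random flow $\Phi_{s,t}:X\to X$. All configurations below are driven by the same clocks, and initial data are independent of the clocks.

We call a law *homogeneous* if it is invariant under the lattice translations $\tau_x$, and *ergodic* if it is also ergodic for them. Let $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$. Under a homogeneous law, the density $\varrho(\eta)=\lim_n|\Lambda_n|^{-1}\sum_{x\in\Lambda_n}\eta(x)$ exists almost surely. Let $\nu_\rho$ be the Bernoulli product measure of density $\rho$.

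### The problem and previous results

Liggett [10], [11, Theorem VIII.3.9] proved that, for irreducible kernels, the homogeneous invariant measures are the mixtures of the $\nu_\rho$. This leaves a basic question.

> If $\mu$ is ergodic with density $\rho$, does $\mu P_t$ converge to $\nu_\rho$?

The difficulty is that ergodicity can be lost in a weak limit. The system might split into ever larger regions of different densities. The known results are as follows.

* For symmetric $p$ the answer is yes, by duality (Liggett and Spitzer; see [11, Theorem VIII.1.47]).
* In $d=1$, Andjel [1] treated nearest-neighbour kernels, and Mountford [12] treated all kernels with a finite nonzero mean. For finite range and nonzero mean, Bahadoran and Mountford [2] also allowed deterministic initial configurations that have a density.
* In $d\ge2$, hydrodynamic limits [13] describe averages over boxes of side proportional to $t$. Bramson and Liggett [4] proved convergence for certain profile and product initial laws. These results do not answer the question for general ergodic $\mu$.
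* For the symmetric nearest-neighbour process, Bertini, Cancrini and Posta [3] proved convergence in $\bar d$, with a rate, when $\mu$ has summable correlations. They deduced that the relative entropy per site tends to zero, and left open whether this holds without summability.

To my knowledge, the question was open for non-symmetric kernels in every dimension $d\ge2$, even for nearest-neighbour jumps. It was also open in $d=1$ for non-symmetric kernels with zero mean or no first moment.

### New results

For homogeneous laws, $\bar d(\mu,\mu')$ is the infimum of $\mathbb P(\eta(0)\ne\eta'(0))$ over homogeneous couplings. Convergence in $\bar d$ implies weak convergence.

**Theorem 1 (convergence).** *Assume (A). If $\mu$ is ergodic with density $\rho$, then*

$$\bar d(\mu P_t,\nu_\rho)\to0\qquad(t\to\infty),$$

*and the relative entropy per site of $\mu P_t$ with respect to $\nu_\rho$ tends to $0$. More generally, for every homogeneous $\mu$ and every $f\in C(X)$,*

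$$\bar d\Big(\mu P_t,\int\nu_{\varrho(\eta)}\,\mu(d\eta)\Big)\to0,\qquad \int\big|P_tf(\eta)-\nu_{\varrho(\eta)}(f)\big|\,\mu(d\eta)\to0 .$$

**Theorem 2 (synchronization).** *Assume (A). If the pair $(\eta_0,\zeta_0)$ has a homogeneous law, then*

$$\lim_{t\to\infty}\mathbb P\big(\eta_t(0)\ne\zeta_t(0)\big)=\mathbb E\,\big|\varrho(\eta_0)-\varrho(\zeta_0)\big| .$$

Section 5 derives a uniform version for arbitrary deterministic configurations, and a one-point random attractor for each density.

Assumption (A) is necessary. If it fails, the support of $p$ lies in a proper subgroup of finite index. The indicator of a uniformly chosen coset of that subgroup is ergodic and never moves.

### Method

The starting point is the argument of Gess [7], which builds on Chueshov and Scheutzow [5], that a monotone, contractive, mean ergodic random dynamical system synchronizes. One compares unordered states with the trajectory of a common upper bound. Contractivity then turns time-averaged information into convergence.

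The exclusion flow is monotone and contracts the density of discrepancies. Here, however, an upper bound has strictly larger density, so it never merges with the states below it. We therefore start the bounds $\eta\vee\xi$ and $\eta\wedge\xi$ at a late time, when the contraction has almost stopped. If synchronization failed, their trajectories would give two conserved, almost disjoint densities that travel at different speeds. A bounded functional measuring the approach of these two densities would then satisfy a Riccati inequality, which is impossible.

This functional is in the spirit of Glimm's interaction potential and of Tartar's div–curl argument [14]; see Fritz and Tóth [6] for compensated compactness in particle systems. We build it from the resolvent of the random walk with kernel $p$, which avoids any scaling limit or moment assumption. The estimates of Section 3 adapt the entropy and block methods of [8, 9].

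## 2. Preliminaries

### The flow

The clocks that ring during a time interval of length less than $1/2$ form a subcritical graph. Hence $\Phi_{s,t}$ is well defined and almost surely continuous on $X$. It preserves the coordinatewise order.

We use the following standard facts [11, Chapters I and VIII]. The semigroup $P_t$ is Feller, every $\nu_\rho$ is invariant, and the algebra $\mathcal C$ of continuous functions with summable single-site oscillations is a core for $L$.

For a homogeneous process, $\mathbb E\eta_t(0)$ is constant. The product of an ergodic system with an i.i.d. field is ergodic, so jointly ergodic configurations remain jointly ergodic at every finite time.

For two configurations $\eta,\xi$, let $q_z(x)$ be the indicator that $\eta-\xi$ takes both values $+1$ and $-1$ on $\{x,x+z\}$. A ring of the clock $(x,x+z)$ changes the sum of $(\eta-\xi)^+$ over these two sites by exactly $-q_z(x)$. For a homogeneous pair this gives

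$$\frac d{dt}\,\mathbb E(\eta_t(0)-\xi_t(0))^+=-\sum_zp(z)\,\mathbb E\,q_{z,t}(0).\tag{1}$$

In particular, $\mathbb P(\eta_t(0)\neq\xi_t(0))$ is non-increasing.

Fix once and for all $w$ with $p(w)>0$, and put

$$j[\eta](x)=\eta(x)(1-\eta(x+w)),\qquad \chi(u)=u(1-u).$$

We have

$$q_w=j[\eta]+j[\xi]-j[\eta\vee\xi]-j[\eta\wedge\xi].\tag{2}$$

Indeed, at $x$ both sides vanish if $\eta$ and $\xi$ are ordered on $\{x,x+w\}$, and both equal $1$ otherwise.

### Kernels

We identify $\varphi\in\ell^1(\mathbb Z^d)$ with the operator $(\varphi f)(x)=\sum_y\varphi(y)f(x+y)$. These operators commute, and products of kernels mean convolutions. For jointly homogeneous random fields put

$$\langle f,g\rangle=\mathbb E[f(0)g(0)],\qquad \|f\|^2=\langle f,f\rangle .$$

The adjoint of $\varphi$ is $\varphi^*(y)=\varphi(-y)$. By the spectral theorem for the translations, $\varphi$ has norm at most $\sup|\hat\varphi|$, and it is a nonnegative operator if $\hat\varphi\ge0$. The same holds on $\ell^2(\mathbb Z^d)$. In particular, probability kernels are contractions.

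Let $G=p-1$ be the generator of the random walk, and let $S=(G+G^*)/2$. Then

$$\langle f,-Sg\rangle=\tfrac12\sum_zp(z)\,\mathbb E\big[(f(z)-f(0))(g(z)-g(0))\big].\tag{3}$$

The symbol of $-S$ is $\psi(k)=\sum_zp(z)(1-\cos k\cdot z)$. By (A), it vanishes only at the origin of the torus. We use three probability kernels:

$$K=K_\ell=\frac{\mathbf 1_{\Lambda_\ell}}{|\Lambda_\ell|},\qquad \Pi=\kappa(\kappa-S)^{-1},\qquad R=\lambda(\lambda-G)^{-1}\qquad(\kappa,\lambda>0).$$

The kernels $K$ and $\Pi$ are symmetric, $\hat\Pi=\kappa/(\kappa+\psi)\in[0,1]$, and

$$S\Pi=\kappa(\Pi-1),\qquad GR=\lambda(R-1).\tag{4}$$

As $\kappa\to0$, $\hat\Pi$ tends boundedly to $\mathbf 1_{\{0\}}$. Hence, for every bounded ergodic field $f$,

$$\|\Pi f-\mathbb Ef(0)\|\to0\qquad(\kappa\to0).\tag{5}$$

For time-dependent fields we write $\|f\|_T^2=T^{-1}\int_0^T\|f_t\|^2dt$.

## 3. Estimates for a single process

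In this section $\eta_t$ is an exclusion process with an arbitrary homogeneous initial law $\mu$, and $\mu_t=\mu P_t$.

### Two tools

Let $\nu=\nu_{1/2}$, and let $\|\cdot\|_\nu$ be the norm of $L^2(\nu)$. For $g\in\mathcal C$, the identity $\int L(g^2)\,d\nu=0$ and the exchangeability of $\nu$ give

$$\mathcal E(g):=-\int gLg\,d\nu=\frac14\sum_{x,z}p(z)\|\nabla_{x,x+z}g\|_\nu^2 .$$

The first tool is the Feynman–Kac bound. Let $t\mapsto V_t\in C(X)$ be piecewise constant, and suppose that $\int V_tg^2d\nu\le\mathcal E(g)+\Gamma\|g\|_\nu^2$ for all $t$ and all $g\in\mathcal C$. Then

$$\mathbb E_\nu\exp\int_0^TV_t(\eta_t)\,dt\le e^{\Gamma T}.\tag{6}$$

To see this, let $V$ be one of the values of $V_t$. Since $\mathcal C$ is a core, $\int g(L+V)g\,d\nu\le\Gamma\|g\|_\nu^2$ on the whole domain of $L$. By Gronwall's inequality, the Feynman–Kac semigroup $e^{s(L+V)}$ has $L^2(\nu)$-norm at most $e^{\Gamma s}$. Composing over the intervals of constancy proves (6).

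The second tool transfers estimates from $\nu$ to $\mu$. Let $Z$ be a bounded functional of the path such that $\eta\mapsto\mathbb E_\eta Z$ is continuous. By the Markov and Feller properties, this covers the integrals in (6) and their squares. Then

$$\mathbb E_\mu Z\le\log2+\limsup_{n\to\infty}\frac1{|\Lambda_n|}\log\mathbb E_\nu\exp\sum_{x\in\Lambda_n}Z\circ\tau_x .\tag{7}$$

Indeed, let $\mu^n$ be the product of the marginal of $\mu$ on $\Lambda_n$ and the marginal of $\nu$ outside $\Lambda_n$. Then $d\mu^n/d\nu\le2^{|\Lambda_n|}$, so Jensen's inequality gives

$$\mathbb E_{\mu^n}\sum_{x\in\Lambda_n}Z\circ\tau_x\le|\Lambda_n|\log2+\log\mathbb E_\nu\exp\sum_{x\in\Lambda_n}Z\circ\tau_x .$$

The average of the translates of $\mu^n$ over $\Lambda_n$ converges weakly to $\mu$. Dividing by $|\Lambda_n|$ proves (7).

### The total dissipation is finite

For $z$ in the support of $p$, let $\mathcal A_z$ be the set of $h\in C(X)$ with $h(\eta^{0,z})=-h(\eta)$. For a probability measure $m$ on $X$ define

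$$D_z(m)=\sup_{h\in\mathcal A_z}\int(2h-h^2)\,dm\in[0,1],\qquad D(m)=\sum_zp(z)D_z(m).$$

The functional $D$ is convex and weakly lower semicontinuous. Optimizing over multiples of $h$ gives

$$\Big|\int h\,dm\Big|\le D_z(m)^{1/2}\,\|h\|_{L^2(m)},\qquad h\in\mathcal A_z.\tag{8}$$

**Lemma 3.** $\displaystyle\int_0^\infty D(\mu_t)\,dt\le4\log2$.

*Proof.* Let $h\in\mathcal A_z$, $g\in\mathcal C$ and $g'(\eta)=g(\eta^{0,z})$. We have

$$h(g^2-g'^2)\le(g-g')^2+\tfrac14h^2(g+g')^2\le(g-g')^2+\tfrac12h^2(g^2+g'^2).$$

Symmetrizing under the exchange of $0$ and $z$ therefore gives

$$\int(2h-h^2)g^2\,d\nu=\int\Big[h(g^2-g'^2)-\tfrac12h^2(g^2+g'^2)\Big]d\nu\le\|\nabla_{0,z}g\|_\nu^2 .$$

Let $\mathcal U$ be the set of finite sums $u=\sum_zp(z)(2h_z-h_z^2)$ with $h_z\in\mathcal A_z$. For $u\in\mathcal U$, the potential $\frac14\sum_{x\in\Lambda_n}u\circ\tau_x$ satisfies the hypothesis of (6) with $\Gamma=0$. By (7),

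$$\int_0^T\mu_t(u_t)\,dt\le4\log2$$

for every piecewise constant map $t\mapsto u_t\in\mathcal U$.

Choose a sequence $u^1=0,u^2,\dots$ that is dense in $\mathcal U$ for the uniform norm. Then $D(m)=\sup_im(u^i)$. Each map $t\mapsto\mu_t(u^i)$ is continuous, so piecewise constant choices give $\int_0^T\max_{i\le N}\mu_t(u^i)\,dt\le4\log2$. Let $N$ and $T$ tend to infinity. ∎

### Block estimates

**Lemma 4.** *For every $\ell$,*

$$\limsup_{T\to\infty}\big\|Kj[\eta]-\chi(K\eta)\big\|_T\le2|\Lambda_\ell|^{-1/2}.$$

*Proof.* Let $m$ be a weak limit point of $T^{-1}\int_0^T\mu_t\,dt$. Lemma 3, convexity and lower semicontinuity give $D(m)=0$. By (8) and homogeneity, $m$ is invariant under the exchange of $x$ and $x+z$ whenever $p(z)>0$. By (A), these exchanges generate all finite permutations. So $m$ is a mixture of the $\nu_\rho$, by de Finetti's theorem.

Since $(Kj[\eta]-\chi(K\eta))(0)$ is a local function, it remains to bound its $L^2(\nu_\rho)$-norm uniformly in $\rho$. Under $\nu_\rho$, the variable $j[\eta](x)$ has mean $\chi(\rho)$ and is independent of $j[\eta](y)$ unless $y\in\{x,x\pm w\}$. Thus

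$$\|Kj[\eta]-\chi(\rho)\|^2\le\frac3{4|\Lambda_\ell|},\qquad \|\chi(K\eta)-\chi(\rho)\|^2\le\|K\eta-\rho\|^2\le\frac1{4|\Lambda_\ell|}.$$

The triangle inequality completes the proof. ∎

**Lemma 5.** *Fix $\ell$ and $\theta>0$, and take $\kappa=\theta/T$. Then*

$$\limsup_{T\to\infty}\|(1-\Pi)K\eta\|_T\le2|\Lambda_\ell|^{-1/2}.$$

*Proof.* We first show that, for any $\kappa>0$ and any configuration $\eta$ with homogeneous law $m$,

$$\|(1-\Pi)K\eta\|^2\le\frac2{|\Lambda_\ell|}+\frac{D(m)}{2\kappa}.\tag{9}$$

The left side is at most $e:=\langle K\eta,(1-\Pi)K\eta\rangle$. Put $\varphi=\Pi K^2$, a symmetric kernel with $0\le\hat\varphi\le1$. By (4),

$$\kappa e=\langle\eta,-S\varphi\eta\rangle\ge\langle\varphi\eta,-S\varphi\eta\rangle .$$

The numbers $c_z=\varphi(0)-\varphi(z)$ are nonnegative, because $\hat\varphi\ge0$. Evaluating the kernel identity $-S\varphi=\kappa(K^2-\varphi)$ at $0$ gives

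$$\sum_zp(z)c_z\le\kappa/|\Lambda_\ell| .$$

By the symmetry of $\varphi$,

$$\Delta_z:=(\varphi\eta)(z)-(\varphi\eta)(0)=c_z(\eta(z)-\eta(0))+F_z(\eta),$$

where $F_z$ is continuous and does not depend on $\eta(0)$ or $\eta(z)$. Hence $(\eta(z)-\eta(0))F_z\in\mathcal A_z$. Using (8) and $D_z\le1$,

$$\mathbb E[(\eta(z)-\eta(0))\Delta_z]\le c_z+D_z(m)^{1/2}\big((\mathbb E\Delta_z^2)^{1/2}+c_z\big)\le2c_z+\tfrac12D_z(m)+\tfrac12\mathbb E\Delta_z^2 .$$

Multiply by $p(z)$, sum over $z$, and use (3) on both sides. This yields

$$2\kappa e\le\frac{2\kappa}{|\Lambda_\ell|}+\frac{D(m)}2+\kappa e,$$

which proves (9).

The left side of (9) is also at most $1$. So for every $s\le T$,

$$\|(1-\Pi)K\eta\|_T^2\le\frac sT+\frac2{|\Lambda_\ell|}+\frac1{2\theta}\int_s^\infty D(\mu_t)\,dt .$$

Let $T\to\infty$, then $s\to\infty$, and apply Lemma 3. ∎

### An approximate conservation law

**Lemma 6.** *For all $t,\kappa>0$,*

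$$\Big\|\Pi\Big(\eta_t-\eta_0-\int_0^tG^*j[\eta_s]\,ds\Big)\Big\|\le7\sqrt{\frac{\kappa t}{p(w)}} .$$

*Proof.* Write $L\eta(x)$ for $L$ applied to the coordinate function at $x$, and put $v[\eta]=L\eta-G^*j[\eta]$. The field in parentheses is $N_t+Y_t$, where $N_t(x)$ is the Dynkin martingale of $\eta(x)$ and $Y_t=\int_0^tv[\eta_s]\,ds$.

For deterministic $F\in\ell^1(\mathbb Z^d)$ let

$$Q(F)=\sum_{x,z}p(z)(F(x+z)-F(x))^2=2(F,-SF)_{\ell^2}.$$

Since $\psi\hat\Pi^2\le\kappa/4$,

$$Q(\Pi F)\le\tfrac\kappa2\|F\|_{\ell^2}^2.\tag{10}$$

The martingale $(\Pi N_t)(0)$ has predictable quadratic variation at most $t\,Q(\Pi\mathbf 1_{\{0\}})$. Hence $\|\Pi N_t\|^2\le\kappa t/2$.

To estimate $Y_t$, note that

$$V_F(\eta):=\sum_xF(x)v[\eta](x)=\sum_{x,z}p(z)\big(F(x+z)-F(x)\big)h_{x,z}(\eta),$$

where $h_{x,z}=\eta(x)(\eta(x+w)-\eta(x+z))$. This function vanishes if $z=w$. Otherwise the sites $x$, $x+w$, $x+z$ are distinct, and $h_{x,z}$ changes sign when the last two are exchanged. That exchange is the composition of the exchanges $(x,x+w)$, $(x,x+z)$, $(x,x+w)$. So for $g\in\mathcal C$ with $\|g\|_\nu=1$,

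$$\Big|\int h_{x,z}\,g^2\,d\nu\Big|\le\|\nabla_{x+w,x+z}g\|_\nu\le2\|\nabla_{x,x+w}g\|_\nu+\|\nabla_{x,x+z}g\|_\nu .$$

We have $\sum_x\|\nabla_{x,x+w}g\|_\nu^2\le4\mathcal E(g)/p(w)$. The Cauchy–Schwarz inequality now gives

$$\int V_F\,g^2\,d\nu\le6\sqrt{\frac{Q(F)\,\mathcal E(g)}{p(w)}}\le\mathcal E(g)+\frac{9\,Q(F)}{p(w)} .$$

Apply (6) to $V_{\Pi F}$ and use (10). With $\sigma^2=9\kappa t/p(w)$, we obtain for every finitely supported $F$

$$\mathbb E_\nu\exp\sum_xF(x)(\Pi Y_t)(x)\le\exp\big(\tfrac12\sigma^2\|F\|_{\ell^2}^2\big).$$

Integrate this inequality over independent centred Gaussian values $F(x)$, $x\in\Lambda_n$, of variance $1/(2\sigma^2)$, with $F=0$ elsewhere. The result is

$$\mathbb E_\nu\exp\sum_{x\in\Lambda_n}\frac{(\Pi Y_t)(x)^2}{4\sigma^2}\le2^{|\Lambda_n|/2}.$$

By (7), $\|\Pi Y_t\|^2\le6\sigma^2\log2\le38\,\kappa t/p(w)$ under the initial law $\mu$. Finally, $\sqrt{38}+\sqrt{1/2}<7$. ∎

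## 4. Synchronization with equilibrium

**Proposition 7.** *Let $\eta_0$ be ergodic with density $\rho$, and let $\xi_0\sim\nu_\rho$ be independent of it. Then $\mathbb P(\eta_t(0)\ne\xi_t(0))\to0$.*

*Proof.* The pair $(\eta_t,\xi_t)$ is ergodic at every time, and $\xi_t\sim\nu_\rho$. Since the densities agree,

$$\delta(t):=\mathbb E(\eta_t(0)-\xi_t(0))^+=\mathbb E(\xi_t(0)-\eta_t(0))^+ .$$

By (1), $\delta(t)$ decreases to a limit $\delta$. Suppose that $\delta>0$.

**Step 1. Parameters and bounding processes.** Put $M=9\delta^{-4}\geq1$. Let $0<\varepsilon\le\sqrt{p(w)}/14$. We will choose $\varepsilon$ at the end, in terms of $\delta$ and $p(w)$ only. Throughout, $C$ denotes constants that depend only on $p(w)$.

Move the origin of time forward so that $\delta(0)\le\delta+\varepsilon^2$. The new initial pair is ergodic and independent of the future clocks. Define the exclusion processes

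$$\alpha_t=\Phi_{0,t}(\eta_0\vee\xi_0),\qquad\beta_t=\Phi_{0,t}(\eta_0\wedge\xi_0).$$

By monotonicity, $\alpha_t\ge\eta_t\vee\xi_t$ and $\beta_t\le\eta_t\wedge\xi_t$. In each inequality the two densities differ by $\delta(0)-\delta(t)\le\varepsilon^2$. Therefore

$$\|\alpha_t-\eta_t\vee\xi_t\|\le\varepsilon,\qquad\|\beta_t-\eta_t\wedge\xi_t\|\le\varepsilon\qquad\text{for all }t\ge0.\tag{11}$$

Fix $\ell$ with $|\Lambda_\ell|\ge\varepsilon^{-2}$. For a time horizon $T$, take

$$\kappa=\varepsilon^2/T,\qquad\lambda=M/T .$$

Write $f\approx g$ if $\|f-g\|_T\le C\varepsilon$ for all sufficiently large $T$. The threshold for $T$ may depend on all previous choices. This relation is preserved by applying probability kernels, including ones that depend on $T$.

**Step 2. Two densities and their currents.** Define

$$A=K(\alpha-\xi),\quad B=K(\xi-\beta),\quad J^+=K(j[\alpha]-j[\xi]),\quad J^-=K(j[\xi]-j[\beta]).$$

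Then $0\le A,B\le1$ and $|J^\pm|\le1$. Both $A$ and $B$ have mean $\delta(0)$.

Since $\xi_t\sim\nu_\rho$, we have $K\xi\approx\rho$. Hence $K\alpha\approx\rho+A$ and $K\beta\approx\rho-B$. By (11), $\eta+\xi\approx\alpha+\beta$, so $K\eta\approx\rho+A-B$.

Lemma 4, applied to $\alpha$, $\beta$ and $\xi$, gives

$$\begin{aligned}J^+&\approx\chi(\rho+A)-\chi(\rho)=(1-2\rho)A-A^2,\\ J^-&\approx\chi(\rho)-\chi(\rho-B)=(1-2\rho)B+B^2.\end{aligned}\tag{12}$$

Lemma 5, with $\theta=\varepsilon^2$, gives

$$\Pi A\approx A,\qquad\Pi B\approx B.\tag{13}$$

**Step 3. The two densities are almost disjoint.** By (2), (11) and Lemma 4 for all four processes,

$$Kq_w\approx\chi(\rho+A-B)+\chi(\rho)-\chi(\rho+A)-\chi(\rho-B)=2AB .$$

By (1), $\int_0^\infty\mathbb E\,q_{w,t}(0)\,dt\le1/p(w)$. Taking expectations and averaging in time, we get for large $T$

$$\frac1T\int_0^T\langle A_t,B_t\rangle\,dt\le C\varepsilon.\tag{14}$$

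**Step 4. The interaction functional.** Define

$$a_t=\Pi A_0+\int_0^tG^*\Pi J^+_s\,ds,\qquad b_t=\Pi B_0+\int_0^tG^*\Pi J^-_s\,ds .$$

Apply Lemma 6 to $\alpha$, $\beta$ and $\xi$, and use that $K$ is a contraction. For all $t\le T$,

$$\|a_t-\Pi A_t\|,\ \|b_t-\Pi B_t\|\le\frac{14\,\varepsilon}{\sqrt{p(w)}}\le1 .$$

Thus $\|a_t\|,\|b_t\|\le2$. Together with (13), we also get

$$a\approx A,\qquad\Pi a\approx A,\qquad b\approx B,\qquad\Pi b\approx B.\tag{15}$$

Set

$$I(t)=\langle Ra_t,b_t\rangle,\qquad\text{so that}\quad|I(t)|\le4\quad\text{on }[0,T].$$

The function $I$ is Lipschitz, and for almost every $t$

$$I'=\langle RG^*\Pi J^+,b\rangle+\langle GRa,\Pi J^-\rangle .$$

By (4) and $G^*=2S-G$, we have $RG^*\Pi=2\kappa R(\Pi-1)-\lambda(R-1)\Pi$. Hence

$$\frac{I'}\lambda=\langle(R-1)\Pi a,J^-\rangle-\langle(R-1)J^+,\Pi b\rangle+\frac{2\kappa}\lambda\langle R(\Pi-1)J^+,b\rangle .$$

The last term is at most $4\varepsilon^2$ in absolute value.

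In the first two terms, substitute (12) and (15). All fields involved have bounded norms, and $\|R-1\|\le2$. The terms containing $1-2\rho$ cancel, leaving

$$\frac{I'}\lambda=\langle(R-1)A,B^2\rangle+\langle(R-1)(A^2),B\rangle+r_1(t),\qquad\frac1T\int_0^T|r_1|\,dt\le C\varepsilon .$$

The terms without $R$ satisfy $\langle A,B^2\rangle+\langle A^2,B\rangle\le2\langle A,B\rangle$, which is controlled by (14). For the terms with $R$, use $u+v\ge2uv$ on $[0,1]^2$ and then Jensen's inequality:

$$\langle RA,B^2\rangle+\langle R(A^2),B\rangle=\sum_yR(y)\,\mathbb E\big[A(y)B(0)\,(A(y)+B(0))\big]\ge2\langle RA,B\rangle^2 .$$

Finally, $|\langle RA_t,B_t\rangle^2-I(t)^2|\le C(\|a_t-A_t\|+\|b_t-B_t\|)$, which is controlled by (15). Altogether, for large $T$,

$$I'(t)\ge\lambda\big(2I(t)^2-r(t)\big),\qquad r\ge0,\qquad\frac1T\int_0^Tr\,dt\le C_1\varepsilon,\tag{16}$$

where $C_1$ depends only on $p(w)$.

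**Step 5. Contradiction.** Choose $\varepsilon$ so that also $C_1M\varepsilon\le\delta^2/4$.

The fields $A_0$ and $B_0$ are ergodic and do not depend on $T$. By (5), both $\Pi A_0$ and $\Pi B_0$ converge in norm to the constant $\delta(0)$ as $T\to\infty$. Since $R$ is a contraction that fixes constants, $I(0)\to\delta(0)^2\ge\delta^2$.

Take $T$ so large that (16) holds and $I(0)\ge3\delta^2/4$. Integrating (16) and using $\lambda T=M$ gives

$$I(t)\ge\frac{\delta^2}2+2\lambda\int_0^tI(s)^2\,ds\qquad(0\le t\le T).$$

Thus $I\ge\delta^2/2$ on $[0,T]$. It follows that $I(T)\ge M\delta^4/2=9/2$, contradicting $|I|\le4$. Hence $\delta=0$. ∎

## 5. Proofs of the theorems, and consequences

*Proof of Theorem 2.* By ergodic decomposition and bounded convergence, we may assume that $(\eta_0,\zeta_0)$ is ergodic, with densities $\rho$ and $\rho'$. Let $U(x)$ be i.i.d. uniform variables on $[0,1]$, independent of everything else. Put

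$$\xi_0(x)=\mathbf 1\{U(x)<\rho\},\qquad\xi_0'(x)=\mathbf 1\{U(x)<\rho'\}.$$

These two configurations are ordered, so $\mathbb E|\xi_t(0)-\xi_t'(0)|=|\rho-\rho'|$ for all $t$. By Proposition 7, $\mathbb E|\eta_t(0)-\xi_t(0)|$ and $\mathbb E|\zeta_t(0)-\xi_t'(0)|$ tend to zero. The triangle inequality finishes the proof. ∎

*Proof of Theorem 1.* Let $\eta_0\sim\mu$ and $\xi_0(x)=\mathbf 1\{U(x)<\varrho(\eta_0)\}$, with $U$ as above. The pair is homogeneous and its two densities agree almost surely. By Theorem 2,

$$\epsilon_t:=\mathbb P(\eta_t(0)\ne\xi_t(0))\to0 .$$

Given $\eta_0$, the law of $\xi_t$ is $\nu_{\varrho(\eta_0)}$. This proves the statements about $\bar d$.

If $f$ depends on $k$ sites, the same coupling gives

$$\int|P_tf(\eta)-\nu_{\varrho(\eta)}(f)|\,\mu(d\eta)\le2k\|f\|_\infty\,\epsilon_t .$$

Uniform approximation extends the convergence to all $f\in C(X)$.

Now let $\mu$ be ergodic with density $\rho\in(0,1)$; the cases $\rho=0,1$ are trivial. Each of $\eta_t$ and $\xi_t$ is determined sitewise by the other and by $|\eta_t-\xi_t|$. So their entropies per site differ by at most the binary entropy of $\epsilon_t$. Since $\mu P_t$ has density $\rho$, this difference equals its relative entropy per site with respect to $\nu_\rho$. ∎

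Contractivity makes Theorem 2 uniform. This yields a statement with no homogeneity assumption.

**Corollary 8.** *For every $\ell$ and $\varepsilon>0$ there is $t_*$ such that, for all $t\ge t_*$ and all deterministic $\eta_0,\zeta_0\in X$,*

$$\limsup_{n\to\infty}\frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}\mathbb P(\eta_t(x)\ne\zeta_t(x))\le\varepsilon+\limsup_{n\to\infty}\frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}\big|K_\ell(\eta_0-\zeta_0)(x)\big| .$$

*Proof.* On the compact set of homogeneous laws $m$ on $X^2$, consider

$$m\mapsto\Big(\mathbb P_m(\eta_t(0)\ne\zeta_t(0))-\mathbb E_m|K_\ell(\eta_0-\zeta_0)(0)|\Big)^+ .$$

These functions are continuous, and they decrease in $t$ by (1). The difference $\varrho(\eta_0)-\varrho(\zeta_0)$ is the conditional expectation of $K_\ell(\eta_0-\zeta_0)(0)$ given the shift-invariant $\sigma$-field. So the functions tend to zero pointwise, by Theorem 2 and Jensen's inequality. Dini's theorem gives $t_*$ such that

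$$\mathbb P_m(\eta_t(0)\ne\zeta_t(0))\le\varepsilon+\mathbb E_m|K_\ell(\eta_0-\zeta_0)(0)|\tag{17}$$

for all $t\ge t_*$ and all homogeneous $m$. Apply (17) to the weak limit points of $|\Lambda_n|^{-1}\sum_{x\in\Lambda_n}\delta_{(\tau_x\eta_0,\tau_x\zeta_0)}$, which are homogeneous. ∎

Our last result is the analogue, for this conservative system, of the one-point random attractor in [7]. Let the clocks $\omega$ run over all real times, with law $\mathbb P$ and time shifts $\vartheta_t$.

**Corollary 9.** *For each $\rho$ there is a configuration $\Xi_\rho(\omega)$ with law $\nu_\rho$, measurable with respect to the clocks up to time $0$, with the following properties.*

1. *For each $t\ge0$, $\Phi_{0,t}(\omega)\Xi_\rho(\omega)=\Xi_\rho(\vartheta_t\omega)$ almost surely.*
2. *For every ergodic $\mu$ of density $\rho$, $\Phi_{-t,0}(\omega)\eta\to\Xi_\rho(\omega)$ in $\mu\otimes\mathbb P$-probability as $t\to\infty$.*

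*Proof.* Let $\gamma(t)$ be the supremum of $\mathbb P_m(\eta_t(0)\ne\zeta_t(0))$ over homogeneous $m$ with both marginals $\nu_\rho$. For such $m$, the last term in (17) is at most $|\Lambda_\ell|^{-1/2}$. Hence $\gamma(t)\to0$.

Let $\xi\sim\nu_\rho$ and $s\ge t$. The pair $(\Phi_{-s,-t}\xi,\xi)$ is homogeneous, has both marginals $\nu_\rho$, and is independent of the clocks in $(-t,0]$. So $\Phi_{-s,0}\xi$ and $\Phi_{-t,0}\xi$ differ at any given site with probability at most $\gamma(t)$. Thus $\Phi_{-t,0}\xi$ converges in probability, and the limit has law $\nu_\rho$.

By Theorem 2, an independent copy of $\xi$ gives the same limit. By Fubini's theorem, the limit is therefore a function $\Xi_\rho(\omega)$ of the past clocks alone. Property 2 follows from Proposition 7. For property 1, let $s\to\infty$ in

$$\Phi_{0,t}(\omega)\,\Phi_{-s,0}(\omega)\,\xi=\Phi_{-s-t,0}(\vartheta_t\omega)\,\xi$$

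and use the continuity of $\Phi_{0,t}(\omega)$. ∎

## References

1. E. D. Andjel, The asymmetric simple exclusion process on $\mathbb Z^d$, *Z. Wahrsch. Verw. Gebiete* 58 (1981).
2. C. Bahadoran and T. S. Mountford, Convergence and local equilibrium for the one-dimensional nonzero mean exclusion process, *Probab. Theory Related Fields* 136 (2006), 341–362.
3. L. Bertini, N. Cancrini and G. Posta, Quantitative ergodicity for the symmetric exclusion process with stationary initial data, arXiv:2101.02487 (2021).
4. M. Bramson and T. M. Liggett, Exclusion processes in higher dimensions: stationary measures and convergence, *Ann. Probab.* 33 (2005).
5. I. Chueshov and M. Scheutzow, On the structure of attractors and invariant measures for a class of monotone random systems, *Dyn. Syst.* 19 (2004).
6. J. Fritz and B. Tóth, Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas, *Comm. Math. Phys.* 249 (2004).
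7. B. Gess, Random attractors for singular stochastic partial differential equations, arXiv preprint (November 2011).
8. M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, *Comm. Math. Phys.* 118 (1988).
9. C. Kipnis and C. Landim, *Scaling Limits of Interacting Particle Systems*, Springer, 1999.
10. T. M. Liggett, Coupling the simple exclusion process, *Ann. Probab.* 4 (1976).
11. T. M. Liggett, *Interacting Particle Systems*, Springer, 1985.
12. T. S. Mountford, An extension of a result of Andjel, *Ann. Appl. Probab.* 11 (2001), 405–418.
13. F. Rezakhanlou, Hydrodynamic limit for attractive particle systems on $\mathbb Z^d$, *Comm. Math. Phys.* 140 (1991).
14. L. Tartar, Compensated compactness and applications to partial differential equations, in *Nonlinear Analysis and Mechanics: Heriot–Watt Symposium IV*, Pitman, 1979.
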